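# A Truly Subquadratic Approximation Scheme for Longest Common Subsequence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that finds a $(1-\varepsilon)$-approximate longest common subsequence of two length-$n$ strings, over any alphabet, in time $O(n^{2-\mathrm{poly}(\varepsilon)})$. No constant-factor approximation in truly subquadratic time was previously known. For fixed $\varepsilon,\eta>0$ and optimum $L$, the algorithm also achieves time $n^{1+\eta}(n/L)^{O(1)}$.

## 1. Introduction

Let $L$ be the length of a longest common subsequence (LCS) of two strings of length at most $n$. Symbols can be compared in constant time. An LCS can be found in time $O(nL+n\log n)$ [Hir77]. Under the Strong Exponential Time Hypothesis, no exact algorithm runs in *truly subquadratic* time, meaning $O(n^{2-\delta})$ for a constant $\delta>0$ [ABV15, BK15].

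### Previous results

- **General strings.** After the polynomial factors of [HSSS19, BCD23], Nosatzki [Nos21], building on [ANSS22], obtained the factor $\exp(\log n/(\log\log n)^{c})$ in linear time. This was the best factor known in truly subquadratic time.
- **Special cases.** Rubinstein, Seddighin, Song and Sun [RSSS19] obtained the factor $O((n/L)^3)$ in truly subquadratic time. For binary strings, [RS20, HL23] find slightly more than half the optimum.
- **Approximation schemes.** Mao and Rubinstein [MR26] gave approximation schemes for both LCS and edit distance in time $n^2/2^{\log^{\Omega(1)}n}$, which is $n^{2-o(1)}$.
- **Edit distance.** A recent OpenAI preprint [OAI26] estimates unit-cost edit distance within $1+\varepsilon$ in time $n^{1+o(1)}$ for fixed $\varepsilon$. This does not settle LCS. Even a $(1+\varepsilon)$-approximation of the insertion–deletion distance determines $L$ only up to $O(\varepsilon n)$. Handling $L=n^{0.999}$ this way would require polynomially small $\varepsilon$.

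### New results

**Theorem 1.** *There is an absolute constant $C$ such that, for every $\varepsilon\in(0,1/2]$, a randomized algorithm running in time $O(n^{2-\varepsilon^{C}})$ outputs a common subsequence whose length is at least $(1-\varepsilon)L$ with probability at least $1-1/n$.*

Thus the factor achievable in truly subquadratic time drops from $n^{o(1)}$ to $1+\varepsilon$. The bound is uniform in $\varepsilon$, so taking $\varepsilon=\log^{-1/(2C)}n$ recovers the LCS theorem of [MR26].

The main algorithm works for an arbitrary match relation. A *chain* is a set of points that is strictly increasing in both coordinates. Write $\operatorname{lis}(Y)$ for the size of a longest chain in $Y$. Common subsequences correspond to chains of matching pairs of positions.

**Theorem 2.** *For every $\eta>0$ there is a constant $C_\eta$ with the following property. Let $X\subseteq[n]^2$ be given by a constant-time membership test, and let $L=\operatorname{lis}(X)$. Given $\varepsilon\in(0,1/2]$ and $1\le\ell\le n$, a randomized algorithm outputs a chain in $X$ in time*
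$$O_\eta\big(n^{1+\eta}\,(2n/\ell)^{\varepsilon^{-C_\eta}}\big).$$
*If $L\ge \ell$, the chain has size at least $(1-\varepsilon)L$ with probability at least $1-1/n$.*

**Corollary 3.** *Fix $\eta>0$. The following hold with high probability.*

*(a) For fixed $\varepsilon$, a $(1-\varepsilon)$-approximate LCS can be found in time $O(n^{1+\eta}(n/L)^{O(1)})$, without knowing $L$. This is $n^{1+\eta+o(1)}$ whenever $L\ge n^{1-o(1)}$.*

*(b) For arbitrary insertion, deletion and substitution costs in $[0,1]$, not necessarily metric, an alignment within additive $\varepsilon n$ of optimal can be found in time $2^{\mathrm{poly}(1/\varepsilon)}n^{1+\eta}$.*

The constants are large. We do not obtain an exponent below $2$ that is independent of $\varepsilon$ for all values of $L$.

### Idea of the proof

A recursion with $\log n$ levels can afford to lose only about an $\varepsilon/\log n$ fraction of the solution per level. To save a polynomial factor in time, it must save a constant factor per level on average. Sampling along straight lines gives such a saving. But when $L=n^{1-\delta}$, an optimal chain can deviate from a line by a constant relative amount at every scale, so sampling loses too much.

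We let each level *delay* the solution instead of losing it. Each subproblem runs in rounds, and each round doubles its budget. We maintain guarantees at all precisions $2^{-i}$ simultaneously.

- The coarsest precision is maintained by sampling along lines.
- Each finer precision $2^{-i}$ is maintained by a learner. It uses cheap earlier rounds to choose a few subproblems to run in the current round.
- When learner $i$ fails, precision $2^{-(i-1)}$ is still available, so the failure costs only $O(2^{-i})$. The learner fails in only about $2^{(1-\Omega(1))i}$ rounds.

The delay per level is therefore the tail of a convergent series, and can be made an arbitrarily small constant. Irregular parts of the optimal chain add a total delay of $O_\varepsilon(\log(n/L))$. The running time is exponential in the total delay, which gives Theorem 2.

Several ingredients have precedents. Recursive sampling of alignments goes back to [AKO10]. Sampling along straight lines, justified by an entropy bound across scales, comes from [MR26]. Predicting from earlier rounds and summing errors over rounds appears in [OAI26]. Our learner is Clarkson's reweighting method [Cla95], with delayed feedback handled by interleaving as in [WO02]. The proof of Theorem 2 is self-contained apart from standard inequalities.

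## 2. Boxes and parameters

Assume $n\ge4$. Logarithms are binary unless written $\ln$, and $z_+=\max(z,0)$. Fix $\gamma\in(0,1]$ with $1/\gamma$ an integer. From now on, constants in $O(\cdot)$ depend only on $\gamma$. A longest chain in an explicit set $Y$ can be found in time $O(|Y|\log|Y|)$.

A *box* is a set $R=(x,x']\times(y,y']$ with integers $x<x'$ and $y<y'$. Its area is $|R|$. Its *complexity* $q(R)$ is the least integer $q\ge0$ such that each side, for some power of two $g\geq1$, has both endpoints divisible by $g$ and length at most $2^qg$.

For powers of two $g,g'\ge1$, the *$(g,g')$-rounding* of $R$ is the largest box inside $R$, if there is one, whose $x$-endpoints are divisible by $g$ and whose $y$-endpoints are divisible by $g'$. A box is a rounding of itself, and a rounding of a rounding is a rounding. A box has at most $(q(R)+1)^2$ distinct roundings.

**Lemma 4.** *For every box $R$ and every $q\ge0$,*
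$$\sum_{R'\subseteq R,\ q(R')\le q}|R'|^{1+\gamma}=O(16^q|R|^{1+\gamma}).$$

*Proof.* A side of length $W$ contains at most $W/g$ intervals of length $mg$ with endpoints divisible by $g$. For each $m\le2^q$, the sum of $(W/g)(mg)^{1+\gamma}$ over powers of two $g\le W/m$ is geometric, and is $O(mW^{1+\gamma})$. Summing over $m$ gives $O(4^qW^{1+\gamma})$. Multiply the bounds for the two sides. ∎

Let $j$ be an integer that is sufficiently large in terms of $\gamma$. We will choose it with $2^j=\mathrm{poly}(1/\varepsilon)$. Put
$$\theta=2^{-j},\qquad J=j+\lceil\log\log n\rceil.$$
For the *precisions* $j\le i\le J+2$, put
$$\kappa_i=16\cdot2^{-i},\qquad \rho_i=(i-j+2)^3,\qquad d_i=5(i+\rho_i+1).$$
For the *learners* $j<i\le J$, put
$$a_i=\lceil i/4\rceil,\quad B_i=2^{a_i},\quad b_i=i^6,\quad D_i=5b_i,\quad k_i=\lceil B_i^{\gamma/2}\rceil.$$
Finally, put
$$K=2^{j+1},\qquad M=2^{20j/\gamma},\qquad Z=MK=2^s,\qquad h_0=2J+s+2.$$

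## 3. The algorithm

The procedure $\mathrm{Solve}(R,h,t)$ returns a chain in $X\cap R$. We call $h$ the *level* and $t$ the *round*. Informally, the procedure looks for a chain of size $2^h$.

Each triple $(R,h,t)$ has its own independent randomness, and all results are memoized. We regard the results for all triples as defined, although only some are evaluated. A result at level $h$ depends only on the randomness at levels at most $h$.

We use two abbreviations.

- $\mathrm{Best}(R,h,t)$ is the longest of the chains $\mathrm{Solve}(R',h,t)$, over all roundings $R'$ of $R$.
- $\mathrm{Scan}(R,h,t)$ is a set of points. It is empty if $t\le0$. If $t\ge1$ and $h\le h_0$, it is $X\cap R$, found by exhaustive search. Otherwise
$$\mathrm{Scan}(R,h,t)=\mathrm{Scan}(R,h-1,t-2)\ \cup\bigcup_{\text{boxes }R'\subseteq R}\mathrm{Best}\big(R',h,t-5q(R')\big).$$

In all cases,
$$\mathrm{Scan}(R,h,t)\supseteq \mathrm{Scan}(R,h-1,t-2).\tag{1}$$

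A call $\mathrm{Solve}(R,h,t)$ is *void*, and returns the empty chain, if $t\le0$ or a side of $R$ is shorter than $2^{h-1}$. A non-void call with $h\le h_0$ searches $R$ exhaustively and returns a longest chain in $X\cap R$.

For $h>h_0$, the pair $(R,h)$ keeps a *pool* of all points that it has obtained in rounds $1,\dots,t$. A non-void call first runs $\mathrm{Solve}(R,h,t-1)$. It then performs the three steps below and returns a longest chain in the pool. In particular, output sizes are nondecreasing in $t$.

### Step 1: background scan

Compute $Y_t=\mathrm{Scan}(R,h-1,t-j)$.

### Step 2: line search

Use coordinates in which $R$ is the unit square. A *line* is a function $\lambda(x)=\alpha x+\alpha'$, where $\alpha\in[1/2,2]$ and $\alpha'\in[-1,1]$ are multiples of $1/Z$. There are at most $9Z^2$ lines.

For $r\in[M]$, the *strip* $S_r$ is the part of $R$ with $x\in(\frac{r-1}M,\frac rM]$. The *cell* $Q_r(\lambda)$ is the part of $S_r$ with $y\in(\lambda(\frac{r-1}M),\lambda(\frac rM)]$. We identify a strip or cell with the possibly empty box that has the same points of $[n]^2$. Both sides of $R$ are at least $M$, so
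$$|S_r|\le2|R|/M,\qquad |Q_r(\lambda)|\le6|R|/M^2.$$
Define the score
$$f_r(\lambda)=\min\Big\{1,\ M2^{-h}\operatorname{lis}\big(\mathrm{Scan}(Q_r(\lambda),h-s,t+d_{j+2})\big)\Big\}.$$

Sample $2^{10j}$ independent uniform indices $r\in[M]$. For each, run $\mathrm{Scan}(S_r,h-s,t+d_{j+2})$. This includes every call and membership test needed to scan a cell inside $S_r$, so it determines $f_r(\lambda)$ for all $\lambda$.

Choose a line $\hat\lambda$ with the largest sample mean of scores. Run $\mathrm{Scan}(Q_r(\hat\lambda),h-s,t+d_{j+2})$ for all $r\in[M]$. Chains in the successive cells of a line concatenate. Hence the pool now contains a chain of size at least $2^h\cdot\frac1M\sum_rf_r(\hat\lambda)$.

### Step 3: learners

Do the following for each $i$ with $j<i\le J$. We omit the subscript $i$ from $a,B,b,D,k$.

Let $g$ be the largest power of two not exceeding $\max\{1,2^{-b}\operatorname{width}(R)\}$, and define $g'$ likewise from the height. An *item* is a box $R'\subseteq R$ with $x$-endpoints divisible by $g$, with $y$-endpoints divisible by $g'$, and with
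$$|R'|\le B^{-2+\gamma/2}|R|.$$
There are fewer than $2^{4b+4}$ items, each of complexity at most $b+1$.

An *option* is a set of at most $B$ items. There are at most $2^{DB}$ options. The value of option $P$ in round $t$ is
$$w_t(P)=\min\Big\{1,\ 2^{-h}\operatorname{lis}\Big(Y_t\cup\bigcup_{R'\in P}\mathrm{Best}(R',h-a,t)\Big)\Big\}.$$
Let $F_t$ be the largest value of any option in rounds $1,\dots,t$, with $F_t=0$ for $t\le0$.

The learner samples $k$ options in every round. We say that $P$ *wins* round $t\geq1$ if
$$w_t(P)>F_{t-D}+2^{-i}\quad\text{and}\quad w_t(P)>w_t(P')\ \text{ for every }P'\text{ sampled in round }t.$$

In round $t$ the learner does two things.

1. If $t>D$, it computes $\mathrm{Best}(R',h-a,t-D)$ for **all** items. From these it finds all values and all winners of round $t-D$.
2. It gives each option $P$ the weight $2^{v(P)}$, where $v(P)$ is the number of rounds among $t-D,t-2D,\dots$ won by $P$. It samples $k$ options independently, in proportion to their weights. It computes $\mathrm{Best}(R',h-a,t)$ for the items of the **sampled** options.

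The pool now contains chains attaining $F_{t-D}$ and the values of the sampled options. Therefore
$$P\text{ does not win round }t\quad\Longrightarrow\quad 2^{-h}|\mathrm{Solve}(R,h,t)|\ge w_t(P)-2^{-i}.\tag{2}$$

**Lemma 5.** *Condition on all randomness at levels below $h$. For any fixed option, the expected number of rounds that it wins is at most $D(DB+2^{i+1}/k)$.*

*Proof.* The conditioning fixes all values $w_t(P)$. Consider one residue class of rounds modulo $D$. A round can have a winner only if $F_t>F_{t-D}+2^{-i}$. Since $F_t\in[0,1]$ is nondecreasing, at most $2^i$ rounds in the class satisfy this.

In such a round, let $\pi$ be the fraction of the total weight held by winners. An additional independent sample strictly beats all $k$ samples with probability at most $1/(k+1)$, so $\mathbb E\pi\le1/k$. The total weight is multiplied by $1+\pi$, so its logarithm increases by at most $2\pi$.

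This logarithm starts at no more than $DB$. It is always at least the number of wins of any one option in the class. Sum over the $D$ classes. ∎

## 4. Running time

Give a non-void call $\mathrm{Solve}(R,h,t)$ the *price*
$$p(R,h,t)=|R|^{1+\gamma}\,2^{t-h}.$$
Give an exhaustive search of $R$ the price $2^{-h_0}|R|$. The price of a Best or a Scan is the total price of the Solve calls and exhaustive searches obtained by expanding its definition.

Thus $\mathrm{Best}(R,h,t)$ has price at most $(q(R)+1)^2p(R,h,t)$. By Lemma 4, the union over $R'$ in the definition of Scan has price
$$O\Big(\sum_{q\geq0}16^q(q+1)^22^{-5q}\Big)\,p(R,h,t)=O(p(R,h,t)).$$
Also $p(R,h-1,t-2)=p(R,h,t)/2$. An exhaustive search performed with $h\le h_0$ and $t\ge1$ has price at most $p(R,h,t)/2$. It follows that
$$\mathrm{Scan}(R,h,t)\text{ has price }O(p(R,h,t)).\tag{3}$$

**Lemma 6.** *The Solve calls and exhaustive searches made directly by a Solve call of price $p$ have total price at most $3p/4$.*

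*Proof.* The case $h\le h_0$ was just noted. For $h>h_0$, the previous round has price $p/2$. We bound the other prices as multiples of $p$, using (3) and $d_{j+2}=5j+O(1)$.

- The background scan contributes $O(2^{-j})$.
- The sampled strips contribute $O(2^{10j}M^{-1-\gamma}Z\,2^{5j})=O(2^{-4j})$.
- The cells of $\hat\lambda$ contribute $O(M\cdot M^{-2-2\gamma}Z\,2^{5j})=O(2^{-4j})$.
- The delayed calls of learner $i$ contribute at most $2^{4b+4}(b+2)^2B\,2^{-5b}\le2^{-i}$.
- The current-round calls of learner $i$ contribute at most
$$kB(b+2)^2\cdot B^{(-2+\gamma/2)(1+\gamma)}\cdot B\ \le\ k(b+2)^2B^{-\gamma}=O(i^{12}2^{-\gamma i/8}).$$

The sum of these terms, including all $i>j$, is at most $1/4$ when $j$ is large. ∎

**Lemma 7.** *For $0\le h\le\log n$ and $t\ge1$, a longest chain in $\mathrm{Scan}((0,n]^2,h,t)$ can be computed in expected time*
$$2^{O(2^j+\sqrt{\log n})}\;t^{O(1)}\;n^{2+2\gamma}\,2^{t-h}.$$

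*Proof.* Call a factor *small* if it is $2^{O(2^j+\sqrt{\log n})}t^{O(1)}$. The quantities $Z$, $2^{h_0}$ and $2^{d_{j+2}}$ are small. So is the number of options, because
$$D_JB_J=O(2^{J/3})=O\big((2^j\log n)^{1/3}\big)=O(2^j+\sqrt{\log n}).$$

Unfold the recursion into a tree, ignoring the savings from memoization. By Lemma 6, the total price in the subtree of a call of price $p$ is at most $4p$. By (3), it suffices to show that each call's own work is at most its price times a small factor.

Consider a non-void call at level $h'$ and round $t'$, with price $p$. Every level at which Solve is called is at least $2$. So the box has area at least $2^{2h'-2}\ge2^{h'}$, and $p\ge2^{t'}$. In particular, $t'=O(t+\log n)$, and the call has at most $p$ non-void subcalls.

Every point was found by an exhaustive search in the call's subtree. So the pool and the outputs of the subcalls have total size $O(2^{h_0}p)$. The call performs a small number of longest-chain computations on these points. Maintaining the integer weights and sampling from them takes small expected time.

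It remains to list the non-void calls inside a Scan. At one level, with round parameter $t''\le t'+d_{j+2}$, the relevant boxes have sides $mg$ and $m'g'$, aligned to powers of two $g$ and $g'$, where $m,m'\le2^{\lfloor (t''-1)/5\rfloor}$. There are $O(2^{t''}\log^2n)$ such shapes. Discard the shapes that are thin enough to be void, and enumerate the positions of the others. Every listed box gives a non-void call and is listed $O(\log^2 n)$ times. This takes time $p$ times a small factor. The same argument applies to the outermost Scan. ∎

## 5. The geometry of an optimal chain

Fix a longest chain $(x_m,y_m)_{m=1}^L$ in $X$. For the analysis, extend it to all $m\in\mathbb Z$ by
$$(x_{m+L},y_{m+L})=(x_m+n,y_m+n).$$

A *block* of level $h$ is a set of indices $\beta=\{m+1,\dots,m+2^h\}$. Its box is
$$\operatorname{Box}(\beta)=(x_m,x_{m+2^h}]\times(y_m,y_{m+2^h}].$$
The width and height of a block are those of its box. The block is *proper* if $1\le m\le L-2^h$. Its *descendants at depth $a$* are its $2^a$ consecutive sub-blocks of level $h-a$. Its *children* are the descendants at depth $1$. Chains inside the boxes of disjoint blocks concatenate.

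A *random block* of level $h$ has $m$ uniform in $[L]$. Up to periodicity, a descendant in a fixed position of a random block is again a random block.

For a random block $\beta$ of level $h$, put
$$\varphi_x(h)=\mathbb E\ln\big(2^{-h}\operatorname{width}(\beta)\big).$$
Define $\varphi_y$ from heights, and let $\varphi=\varphi_x+\varphi_y$. By Jensen's inequality, $\varphi_x$ and $\varphi_y$ are nondecreasing. They lie in $[0,\ln(n/L)]$, since the width is at least $2^h$ and has mean $2^hn/L$.

Put $\Phi=2\ln(n/L)$ and $\Delta(h,a)=\varphi(h+1)-\varphi(h-a)$. Telescoping gives
$$\sum_{h\ge a}\Delta(h,a)\le(a+1)\Phi.\tag{4}$$

A depth-$a$ descendant of $\beta$ is *$\rho$-narrow in $\beta$* if its width is less than $2^{-a-\rho}\operatorname{width}(\beta)$, or if the same holds for heights.

**Lemma 8.** *Let $\rho\ge4$ and $a\le h$. The depth-$a$ descendant in any fixed position of a random level-$h$ block is $\rho$-narrow with probability at most $8\Delta(h,a)/\rho$.*

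*Proof.* We treat widths. Adding the corresponding bound for heights gives the lemma. Write $\Delta_x=\varphi_x(h+1)-\varphi_x(h-a)$ and $\mu=2^a$.

Let $(v_r)_{r\in\mathbb Z}$ be the widths of consecutive level-$(h-a)$ blocks, indexed so that $\beta$ consists of positions $0,\dots,\mu-1$. This sequence is stationary. Let $r_0$ be the fixed position. Let $A_r$ be the mean of $v_r,\dots,v_{r+2\mu-1}$, and let $\psi(z)=z-1-\ln z\ge0$. Then
$$\sum_{r=0}^{2\mu-1}\mathbb E\,\psi(v_{r_0}/A_{r_0-r})=\sum_{r=0}^{2\mu-1}\mathbb E\,\psi(v_r/A_0)=2\mu\Delta_x.$$

For the $\mu$ values $r=r_0,\dots,r_0+\mu-1$, the window defining $A_{r_0-r}$ contains $\beta$. So $A_{r_0-r}\ge\operatorname{width}(\beta)/(2\mu)$. If $v_{r_0}<2^{-\rho}\operatorname{width}(\beta)/\mu$, each of these $\mu$ ratios is below $2^{1-\rho}$. Its $\psi$-value is then at least $(\rho-1)\ln2-1\ge\rho/4$. Hence this event has probability at most $8\Delta_x/\rho$. ∎

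For a block $\beta$ of level $h>h_0$, we use two notions of regularity.

- $\beta$ is *smooth* if, for every precision $i$, neither its first nor its last depth-$i$ descendant is $\rho_i$-narrow in $\beta$.
- Rescale $\operatorname{Box}(\beta)$ to $(0,Z]^2$. Then $\beta$ is *straight* if, for every $m\in[Z]$, the upper right corner of the box of its $m$-th depth-$s$ descendant is within $1$ of $(m,m)$ in each coordinate.

**Lemma 9.** *A random block of level $h>h_0$ fails to be straight with probability at most $Z^2\Delta(h,s)$.*

*Proof.* The relative widths of the $Z$ descendants form a probability distribution $\pi$. If the condition on $x$-coordinates fails, then $\pi$ has total variation distance more than $1/Z$ from the uniform distribution $U$. Pinsker's inequality then gives $\mathrm{KL}(U\|\pi)\ge2/Z^2$. But
$$\mathbb E\,\mathrm{KL}(U\|\pi)=\varphi_x(h)-\varphi_x(h-s).$$
Apply Markov's inequality, and add the corresponding bound for heights. ∎

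## 6. The delay at one level

### 6.1 A simultaneous guarantee for all precisions

Let $\beta$ be a proper block of level $h\ge J+2$, and let $i$ be a precision. Call a depth-$i$ descendant *inner* if it is neither first nor last.

Let $g$ be the largest power of two that is at most the widths of both the first and the last depth-$i$ descendants. Define $g'$ likewise from heights. Let $R_i(\beta)$ be the $(g,g')$-rounding of $\operatorname{Box}(\beta)$. These boxes have three properties.

- **(R1)** $R_i(\beta)$ contains the boxes of all inner depth-$i$ descendants, since rounding moves each endpoint by less than $g$ or $g'$. In particular, its sides are at least $2^{h-1}$.
- **(R2)** For $i>j$, the box $R_{i-1}(\beta)$ is a rounding of $R_i(\beta)$, since $g$ and $g'$ are nonincreasing in $i$.
- **(R3)** If $\beta$ is smooth, then $5q(R_i(\beta))\le d_i$, since $g>2^{-i-\rho_i-1}\operatorname{width}(\beta)$, and likewise for $g'$.

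Put
$$V_i(\beta,t)=2^{-h}|\mathrm{Best}(R_i(\beta),h,t)|.$$
This is nondecreasing in $t$. By (R2), it is also nondecreasing in $i$.

We define a *guarantee* $u_t(\beta)$ for every proper block. At levels $h\le h_0$, let $u_t(\beta)=1$ for $t\ge1$, and $u_t(\beta)=0$ otherwise. At levels $h>h_0$, let $c_t(\beta)$ be the mean over the two children of $u_t$ if $\beta$ is smooth, and of $u_{t-2}$ if it is not. Then set
$$u_t(\beta)=\min\Big\{c_t(\beta),\ \min_{j\le i\le J+2}\big(V_i(\beta,t)+\kappa_i\big)\Big\}.$$

The following facts hold by induction on the level.

- **(U1)** Both $u_t$ and $c_t$ lie in $[0,1]$, are nondecreasing in $t$, and vanish for $t\le0$.
- **(U2)** $u_t(\beta)$ is at most the mean of $u_t$ over the descendants at any fixed depth. So is $c_t(\beta)$, for any depth at least $1$.
- **(U3)** At all levels $h\ge J+2$, we have $V_i(\beta,t)\ge u_t(\beta)-\kappa_i$. For $h\le h_0$ this follows from (R1) and exhaustive search.

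We will also use that any sequence $z_t$ with the properties in (U1) satisfies
$$\sum_t(z_t-z_{t-\tau})\le\tau\qquad\text{for every integer }\tau\ge0.\tag{5}$$

**Lemma 10.** *Let $\beta$ be a proper block of level $h$ with $\operatorname{Box}(\beta)\subseteq R$. For every precision $i$, the set $\mathrm{Scan}(R,h,t+d_i)$ contains a chain in $\operatorname{Box}(\beta)$ of size at least $2^h(u_t(\beta)-\kappa_i)$.*

*Proof.* Use induction on $h$. The cases $t\le0$ and $h\le h_0$ are immediate.

If $\beta$ is smooth, then by (R3) the set contains $\mathrm{Best}(R_i(\beta),h,t')$ for some $t'\ge t$. Apply (U3).

Otherwise, apply the induction hypothesis to both children inside $\mathrm{Scan}(R,h-1,t-2+d_i)$. Concatenating the two chains gives at least $2^h(c_t(\beta)-\kappa_i)$ points, and $c_t(\beta)\ge u_t(\beta)$. ∎

For the rest of this section, fix a proper block $\beta$ of level $h>h_0$, and condition on all randomness at lower levels. This fixes $c_t=c_t(\beta)$ and the guarantees of all descendants at positive depth. We want to bound $\sum_t(c_t-u_t(\beta))$.

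Define
$$e_i(t)=\big(c_t-\kappa_i-V_i(\beta,t)\big)_+,$$
so that $c_t-u_t(\beta)=\max_ie_i(t)$. Since $V_i\ge V_{i-1}$ and $\kappa_{i-1}=2\kappa_i$, we have $e_i(t)\le e_{i-1}(t)+\kappa_i$. Hence
$$e_i(t)\le e_{i-1}(t)+\min\{\kappa_i,e_i(t)\}.$$
Since $\kappa_{J+1}+\kappa_{J+2}\le\kappa_J$, iterating gives the key inequality
$$c_t-u_t(\beta)\ \le\ e_j(t)+\sum_{i=j+1}^{J}\min\{\kappa_i,e_i(t)\}+\kappa_J.\tag{6}$$

For $j\le i\le J$, put $\tau_i=j+2i+d_{i+2}=O(i^3)$. By (1), (R1) and Lemma 10, the background scan has the following property.

- **(B)** In $\mathrm{Solve}(R_i(\beta),h,t)$, for every inner depth-$i$ descendant $\beta'$, the set $Y_t$ contains a chain in $\operatorname{Box}(\beta')$ of size at least $2^{h-i}(u_{t-\tau_i}(\beta')-\kappa_{i+2})$.

### 6.2 The coarsest precision

**Lemma 11.** *We always have $\sum_te_j(t)\le\tau_j$. If $\beta$ is straight, then $\mathbb E\sum_te_j(t)\le\theta\tau_j$.*

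*Proof.* By (B) and (U2),
$$V_j(\beta,t)\ge c_{t-\tau_j}-\kappa_{j+2}-2\theta.$$
So $e_j(t)\le c_t-c_{t-\tau_j}$, and (5) gives the first claim. For the second, it now suffices to show that $\Pr[e_j(t)>0]\le\theta$ for each $t\ge1$.

Consider the line search in $R=R_j(\beta)$. Rescale $\operatorname{Box}(\beta)$ to $(0,Z]^2$, and call its depth-$s$ descendants *pieces*. By straightness, the box of piece $m$ lies in $(m-2,m+1]^2$.

By (R1), each side of $R$ is obtained by removing at most $\theta Z+1\le Z/4$ from each end of $(0,Z]$. In the unit coordinates of $R$, the diagonal of $\operatorname{Box}(\beta)$ therefore has slope in $[1/2,2]$ and intercept in $[-1/2,1/2]$. Round both to the nearest multiple of $1/Z$. This gives a line $\lambda^*$ that, over the width of $R$, is within vertical distance $1$ of the diagonal in the $(0,Z]^2$ coordinates.

Let $\xi_0<\dots<\xi_M$ be the strip boundaries in these coordinates. Consecutive boundaries are at most $K$ apart. Assign piece $m$ to cell $r$ if its box lies in $R$ and
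$$\xi_{r-1}+3\le m\le\xi_r-2.$$
Its box then lies in $Q_r(\lambda^*)$. Each cell is assigned at most $K$ pieces.

At most $2\theta Z$ pieces fail to lie in $R$. A piece in $R$ has $\xi_0\le m\le\xi_M+1$, so it is unassigned only if $\xi_r-2<m<\xi_r+3$ for some $r$. Thus the fraction of unassigned pieces is at most
$$2\theta+5(M+1)/Z\le7\theta.$$

By Lemma 10, $f_r(\lambda^*)\ge\frac1K\sum_{\beta'}(u_t(\beta')-\kappa_{j+2})$, where the sum is over the pieces assigned to cell $r$. The cap in the definition of $f_r$ does not affect this, because the right side is at most $1$. By (U2) and $\kappa_{j+2}=4\theta$,
$$\frac1M\sum_rf_r(\lambda^*)\ge c_t-11\theta.$$

All scores are fixed by the conditioning. By Hoeffding's inequality, the sample mean of every line is within $\theta$ of its true mean, except with probability
$$18Z^2\exp(-2\cdot2^{10j}\theta^2)\le\theta.$$
Outside this event, $V_j(\beta,t)\ge c_t-13\theta\ge c_t-\kappa_j$, so $e_j(t)=0$. ∎

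### 6.3 The finer precisions

Fix $j<i\le J$. Call the $B_i$ descendants of $\beta$ at depth $a_i$ its *parts*. Let $\nu_i(\beta)$ be the fraction of parts whose own first or last depth-$(i+2)$ descendant is $(b_i/2)$-narrow in $\beta$. These descendants have depth $a_i+i+2\le\min\{h,b_i/2\}$ in $\beta$.

**Lemma 12.**
$$\mathbb E\sum_t\min\{\kappa_i,e_i(t)\}\le O(i^{12}2^{-\gamma i/16})+\tau_i\nu_i(\beta).$$

*Proof.* Consider learner $i$ for the box $R=R_i(\beta)$ at level $h$, and omit subscripts as before. Call a part $\beta'$ *good* if it is neither first nor last and $R_{i+2}(\beta')$ is an item. Call the other parts *bad*.

We first count the bad parts. By (R1) and $a\le i$, all parts except the first and last have their boxes in $R$. By Cauchy–Schwarz, the square roots of the areas of these boxes sum to at most $\sqrt{|R|}$. So at most $B^{1-\gamma/4}$ of them have area above $B^{-2+\gamma/2}|R|$.

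Suppose a part $\beta'$ is not counted by $\nu_i(\beta)$. Then its first and last depth-$(i+2)$ descendants have widths at least $\max\{1,2^{-b}\operatorname{width}(R)\}$, and likewise for heights. So $R_{i+2}(\beta')$ meets the divisibility conditions for an item. The fraction of bad parts is therefore at most
$$2/B+B^{-\gamma/4}+\nu_i(\beta).\tag{7}$$

Define
$$P^*=\{R_{i+2}(\beta'):\beta'\text{ good}\},\qquad \zeta_t=\frac1B\sum_{\beta'\text{ bad}}\big(u_t(\beta')-u_{t-\tau_i}(\beta')\big).$$
The option $P^*$ depends only on the fixed optimal chain.

To bound its value, use (U3) at precision $i+2$ in each good part. In the bad parts, use the chains from (B), together with (U2). These chains omit only the first and last depth-$i$ descendants of $\beta$. Concatenating gives
$$w_t(P^*)\ge c_t-\zeta_t-\kappa_{i+2}-2\cdot2^{-i}=c_t-\zeta_t-6\cdot2^{-i}.$$

If $P^*$ does not win round $t$, then (2) gives $V_i(\beta,t)\ge c_t-\zeta_t-7\cdot2^{-i}$, and hence $e_i(t)\le\zeta_t$. Each round that $P^*$ wins contributes at most $\kappa_i$ to the sum. By Lemma 5, (5) and (7), the expected sum is at most
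$$16\cdot2^{-i}D\big(DB+2^{i+1}/k\big)+\tau_i\big(2/B+B^{-\gamma/4}+\nu_i(\beta)\big).$$
Substitute $D=5i^6$, $B=\Theta(2^{i/4})$, $k\ge B^{\gamma/2}$ and $\tau_i=O(i^3)$. ∎

## 7. Proofs of the main results

### Summing over levels

Fix an integer $T\ge1$. Define the *delay* of a proper block by
$$\Lambda(\beta)=\sum_{t=1}^T\big(1-u_t(\beta)\big).$$
It is zero at levels at most $h_0$. By monotonicity, $1-u_T(\beta)\le\Lambda(\beta)/T$.

At a higher level, $\sum_{t=1}^T(1-c_t(\beta))$ is at most the mean delay of the children, plus $2$ if $\beta$ is not smooth. Combining this with (6) and Lemmas 11 and 12 gives
$$\mathbb E\Lambda(\beta)\le\frac12\sum_{\beta'\text{ child}}\mathbb E\Lambda(\beta')+T\kappa_J+\sigma+G(\beta).\tag{8}$$
Here
$$\sigma=\theta\tau_j+\sum_{i>j}O(i^{12}2^{-\gamma i/16})=O(2^{-\gamma j/20})$$
and
$$G(\beta)=2\cdot\mathbf 1[\beta\text{ not smooth}]+\tau_j\mathbf 1[\beta\text{ not straight}]+\sum_{i=j+1}^J\tau_i\nu_i(\beta).$$

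The nonnegative quantity $G$ depends only on the geometry of the chain, and is defined for improper blocks too. Let $G_h$ be its mean for a random block of level $h$. Lemmas 8 and 9, with (4), give
$$\sum_{h>h_0}G_h\le\Phi\Big(\sum_{i\ge j}\frac{32(i+1)}{\rho_i}+\tau_jZ^2(s+1)+\sum_{i>j}\frac{32\tau_i(a_i+i+3)}{b_i}\Big).$$
The first sum in parentheses is $O(j)$, and the last is $O(\sum_i i^{-2})$. Therefore
$$\sum_{h>h_0}G_h\le\Gamma\Phi\qquad\text{for some }\Gamma=2^{O(j)}\text{ independent of }n.$$

Let $\Lambda_h$ be $1/L$ times the sum of $\mathbb E\Lambda(\beta)$ over all proper blocks of level $h$. Children of proper blocks are proper. Each block is the left child of one block and the right child of one block. So (8) implies
$$\Lambda_h\le\Lambda_{h-1}+T\kappa_J+\sigma+G_h.$$
Since $\kappa_J\log n\le16\theta$, every $h\le\log n$ satisfies
$$\Lambda_h\le16\theta T+\sigma\log n+\Gamma\Phi.\tag{9}$$

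### Proof of Theorem 2

Choose $\gamma\le\eta/4$. Take the least admissible $j$ with $32\theta\le\varepsilon$ and $\sigma\le\gamma\varepsilon$. Then $2^j$ and $\Gamma$ are $\varepsilon^{-O(1)}$. Set
$$H=\max\{0,\lfloor\log(\varepsilon\ell)\rfloor\},\qquad T=\Big\lceil\gamma\log n+\frac{2\Gamma}{\varepsilon}\ln\frac n\ell\Big\rceil.$$
One *trial* returns a longest chain in $\mathrm{Scan}((0,n]^2,H,T+d_j)$.

**Time.** We have $2^{-H}\le2/(\varepsilon\ell)$ and $2^T\le2n^\gamma(n/\ell)^{2\Gamma/\varepsilon}$. By Lemma 7, the expected time of a trial is at most
$$n^{1+3\gamma}\,2^{O(\sqrt{\log n})}\,(2n/\ell)^{\varepsilon^{-O(1)}}.\tag{10}$$
This holds whether or not $L\ge\ell$.

**Accuracy.** Suppose $L\ge\ell$. If $H\le h_0$, the trial is exact. Otherwise $2^H\le\varepsilon L$, so there are $L-2^H\ge(1-\varepsilon)L$ proper blocks of level $H$.

Group these blocks by their starting index modulo $2^H$. The blocks in one group are disjoint, so the chains given by Lemma 10 concatenate. Averaging over the $2^H$ groups shows that the output has size at least
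$$\sum_{\beta\text{ proper, of level }H}\big(u_T(\beta)-\kappa_j\big).$$
By (9) and $\Phi\le2\ln(n/\ell)$, its expected size divided by $L$ is at least
$$1-\varepsilon-16\theta-\frac{\Lambda_H}T\ \ge\ 1-\varepsilon-32\theta-\frac{\sigma\log n+\Gamma\Phi}{T}\ \ge\ 1-3\varepsilon.$$
The output is always a chain in $X$, so its size never exceeds $L$. By Markov's inequality, it has size at least $(1-6\varepsilon)L$ with probability at least $1/2$.

**Amplification.** Abort a trial, returning the empty chain, if it exceeds four times the bound (10). It still succeeds with probability at least $1/4$. Return the best of $O(\log n)$ independent trials, and replace $\varepsilon$ by $\varepsilon/6$. Since $2^{O(\sqrt{\log n})}\log n=O(n^\gamma)$, the stated time bound follows. ∎

### Proof of Theorem 1

Take $\eta=1/4$ in Theorem 2. Put
$$\delta=\varepsilon^{C_{1/4}}/4,\qquad \ell=\lceil2n^{1-\delta}\rceil.$$
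Hirschberg's algorithm [Hir77] finds an LCS in time $O(nL+n\log n)$. Run it with a time limit of $O(n\ell+n\log n)=O(n^{2-\delta})$, large enough that it finishes whenever $L\le\ell$.

If it does not finish, then $L>\ell$. Apply Theorem 2 to the set of matching pairs of positions. This takes time $O(n^{5/4}\cdot n^{1/4})$. The total time is $O(n^{2-\delta})$, and $\delta\ge\varepsilon^{C_{1/4}+2}$. ∎

### Proof of Corollary 3

(a) Run Theorem 2 with $\ell=n,n/2,n/4,\dots$, and stop when the output has size at least $\ell$. At that point $L\ge\ell$, so the guarantee applies. With high probability, the process stops no later than the first value $\ell\le L/2$. If $\ell$ drops below $1$, use the exact algorithm.

(b) The cost of an alignment equals the cost of deleting one string and inserting the other, minus the savings of its aligned pairs. Each pair saves at most $2$, and pairs with negative savings can be omitted. Round the savings down to multiples of $\varepsilon$, losing at most $\varepsilon n$. It remains to find a heavy chain for integer weights $0\le w(x,y)\le W=\lceil2/\varepsilon\rceil$.

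Replace each pair $(x,y)$ by the points
$$\big(W(x-1)+r,\ W(y-1)+r\big),\qquad 1\le r\le w(x,y).$$
A weighted chain gives a chain of new points whose size equals its weight.

Conversely, split a chain of new points into maximal runs in which consecutive points share their original $x$ or their original $y$. The index $r$ strictly increases along a run, so the length of the run is at most the weight of its last pair. These last pairs form a chain, whose weight is at least the size of the given chain.

Apply Theorem 2 on $[Wn]^2$ with $\ell=n$. It loses at most $\max\{n,\varepsilon Wn\}=O(n)$ units of weight, which is $O(\varepsilon n)$ in cost. Rescale $\varepsilon$. ∎
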